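\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Cutoff for Gibbs Samplers on the Simplex]{Cutoff for Gibbs Samplers on the Simplex with Any Transitive Geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Abstract}

We prove that the Gibbs sampler which redistributes mass uniformly along the edges of a graph has total variation cutoff on every growing sequence of connected vertex-transitive graphs. We find the order of the mixing time in all cases, and its exact asymptotics whenever the spectral gap of the graph tends to zero.

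\section{Introduction}

A sequence of Markov chains has \textit{cutoff} if its distance to stationarity falls from nearly $1$ to nearly $0$ in a negligible fraction of the mixing time. Proofs of cutoff usually depend on a detailed description of the underlying geometry. We study a Gibbs sampler on a continuous state space for which symmetry alone is enough.

Let $(V,E)$ be a connected vertex-transitive simple graph with $n$ vertices and degree $m$, for instance a Cayley graph. Let $\mu$ be the uniform distribution on the simplex $\Delta=\{\eta\in[0,1]^V:\sum_x\eta_x=1\}$. A step of the sampler picks an edge $xy$ and a number $U\in[0,1]$ uniformly, and makes the replacement
\[
(\eta_x,\eta_y)\longmapsto\bigl(U(\eta_x+\eta_y),\,(1-U)(\eta_x+\eta_y)\bigr).
\]
This chain is also known as the Kipnis--Marchioro--Presutti model \cite{KMP}. If $\mathsf P$ is its kernel, its \textit{mixing time} is
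\[
\tau(\epsilon)=\min\Bigl\{k:\sup_{\eta\in\Delta}\|\mathsf P^k(\eta,\cdot)-\mu\|_{TV}\le\epsilon\Bigr\}.
\]
Let $K$ be the kernel of simple random walk on the graph, let $0=\lambda_1<\lambda_2\le\dots\le\lambda_n$ be the eigenvalues of $I-K$, and put $\gamma=\lambda_2$. Define $t_*$ by
\[
\sum_{j=2}^n e^{-\lambda_jt_*}=\frac1n,\qquad\text{so that}\qquad \frac{\log n}{\gamma}\le t_*\le\frac{2\log n}{\gamma}.
\]

\begin{thm}[Cutoff on Transitive Graphs]\label{ThmCutoff}
Along every sequence of connected vertex-transitive graphs with $n\to\infty$, and for every fixed $\epsilon\in(0,1)$,
\[
\frac{\tau(\epsilon)}{\tau(1-\epsilon)}\longrightarrow1 .
\]
Moreover,
\[
(1-o(1))\frac{nt_*}{2}\le\tau(\epsilon)\le(3+o(1))\frac{n\log n}{\gamma}.
\]
\end{thm}

\begin{thm}[Location of the Cutoff]\label{ThmLocation}
If in addition $\gamma\to0$, then $\tau(\epsilon)=(1+o(1))\,nt_*/2$.
\end{thm}

For example, $\tau(\epsilon)\sim kL^2n\log n/(4\pi^2)$ on the torus $\mathbb Z_L^k$ with $k$ fixed, and $\tau(\epsilon)\sim kn\log n/4$ on the hypercube $\mathbb Z_2^k$.

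Randall and Winkler \cite{RW} analyzed the sampler on the cycle, and Smith \cite{SmithSimplex} found the order of its mixing time on the complete graph. For general Cayley graphs, Theorem 1 of Smith \cite{Smith} gives the upper bound $(108+o(1))\,n\log n/\gamma$ and a lower bound of order $n/\gamma$ (the gap $\widehat\gamma$ in that theorem is $2\gamma/n$). Chen et al.\ \cite{Chen} extended the upper bound, of order $\log n$ times the one-particle relaxation time, to all connected graphs. Theorem \ref{ThmCutoff} shows that the logarithm is needed on every transitive graph, and that the transition is always sharp. The spectral gap of the sampler on general graphs is studied in \cite{KQS,CQSgap}.

Cutoff was proved on the path by Caputo, Labb\'e and Lacoin \cite{CLL}, and in Wasserstein distance on the complete graph by Caputo, Quattropani and Sau \cite{CQSmf}. Jain and Mizgerd \cite{JM} proved total variation cutoff for Kac's walk on the sphere from a coordinate start. That walk corresponds to the complete graph with $U$ drawn from $\mathrm{Beta}(\frac12,\frac12)$. For the exclusion process, Hermon, Kozma and Salez \cite{HKS} proved cutoff under a heat kernel condition which covers tori, but not hypercubes or expanders.

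On expanders, our proof gives cutoff but locates it only within the bounds of Theorem \ref{ThmCutoff}, which differ by a factor of at most $6+o(1)$. The formula of Theorem \ref{ThmLocation} can fail there. To see this, start at a corner of $\Delta$ and follow the larger share at each update. Since $\E\log\max(U,1-U)=\log2-1$, mixing takes at least $(1-o(1))\,n\log n/(2-2\log 2)$ steps, whereas $nt_*/2\sim n\log n$ on the complete graph.

\section{General Strategy and the Scale Process}

We work in continuous time, updating each edge at rate $1/m$. Each vertex is then updated at rate $1$. Let $d(t)$ be the worst-case total variation distance to $\mu$ at time $t$. Since $\gamma^{-1}=O(n^2)$ on regular graphs, all times below are at most $n^3$.

Put $\ell=\log n$. All statements are for large $n$. We write $A\preceq B$ if $A\le\ell^CB$ with an \textit{absolute} exponent $C$. A quantity is \textit{negligible} if it is $O(n^{-k})$ for every $k$, and \textit{with high probability} means with probability $1-o(1)$. Products and quotients of vectors are taken entrywise. For $v\in\mathbb R^V$, let $\bar v$ be the average of its entries and let $v^\circ=v-\bar v$. A \textit{gauge} is a seminorm $N$ with $N(v)\le\|v^\circ\|_2$.

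Let $P_t=e^{-t(I-K)/2}$ and $b(t)=\|(P_t\delta_x)^\circ\|_2$. By transitivity,
\[
b(t)^2=P_{2t}(x,x)-\frac1n=\frac1n\sum_{j\ge2}e^{-\lambda_jt}.
\]
Thus $b$ is log-convex and $nb(t_*)=1$. Since $\sum_j\lambda_j=n$,
\begin{equation}\label{EqHeat}
e^{-sn/(n-1)}\le b(r+s)^2/b(r)^2\le e^{-\gamma s}.
\end{equation}
We will also use the theorem of Mader and Watkins that at least $m$ edges leave every nonempty proper subset of $V$ \cite[Lemma 3.3.3]{GR}.

Associate with an update $(xy,U)$ the stochastic matrix $R$ which replaces both $v_x$ and $v_y$ by $Uv_x+(1-U)v_y$ in a column vector $v$. That is,
\begin{equation}\label{EqJump}
Rv-v=(v_x-v_y)\bigl(U\delta_y-(1-U)\delta_x\bigr).
\end{equation}
The sampler sends the row vector $\eta$ to $\eta R$. Let $M_{s,t}$ be the product of the matrices of the updates in $(s,t]$, with the latest on the \textit{left}, and let $M_t=M_{0,t}$. Then $\E M_t=P_t$. We call $M_tv$ the \textit{scale process}. It is the hidden parameter model of \cite{DFG}, also used in \cite{KQS,JM}.

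Let $\xi$ have independent $\mathrm{Exp}(1)$ entries and be independent of $M_t$. For nonzero $v\ge0$, let $\mu_v$ be the law of $v\xi/\ip v\xi$. The following representation is known; we include the construction for later use.

\begin{lemma}[Scale Representation]\label{LemScale}
Started from $\mu_v$, the sampler has law $\E\mu_{M_tv}$ at time $t$. Started from a point $\eta$, it has the law of
\[
\sum_y\eta_y\,\frac{\xi\,(M_t\delta_y)}{\ip{\xi}{M_t\delta_y}}.
\]
Except with negligible probability, all column sums of all $M_{s,t}$ with $s\le t\le n^3$ are at most $\ell^2$.
\end{lemma}

\begin{proof}
Fix the times and edges of the updates, and let $F$ be the product of their matrices with the latest on the right. Let $\xi^0$ have independent $\mathrm{Exp}(1)$ entries, and put
\begin{equation}\label{EqConstruction}
\xi=\xi^0F,\qquad M(x,y)=\xi^0_yF(y,x)/\xi_x .
\end{equation}
For a single update on $xy$, $M$ is the update matrix with parameter $\xi^0_x/(\xi^0_x+\xi^0_y)$. This parameter is uniform and independent of $\xi$, and $\xi$ has the law of $\xi^0$. By induction, for any number of updates, $M$ has the law of $M_t$ and is independent of $\xi$. The first two claims follow from $(v\xi^0)F=\xi\,(Mv)$ and $\xi^0_y=\ip{\xi}{M\delta_y}$. The $y$th column sum is $W=\E[\xi^0_y\mid M]$, so $\E e^{W/2}\le2$. A union bound over pairs of update times gives the last claim.
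\end{proof}

Let $\nu_h$ be the law of $(1+h)\xi$, so that $\mu_{1+h}$ is its image under normalization. For $\|h\|_\infty,\|h'\|_\infty<1$, direct integration gives
\begin{equation}\label{EqKernel}
\int\frac{d\nu_h}{d\nu_0}\frac{d\nu_{h'}}{d\nu_0}\,d\nu_0=\mathcal K(h,h'):=\prod_x\frac1{1-h_xh'_x}=\sum_{\alpha\in\mathbb N^V}h^\alpha h'^\alpha .
\end{equation}
For an arbitrary vertex $o$, we write
\[
\theta_t=nM_t\delta_o,\qquad W_t=\bar\theta_t,\qquad h_t=\theta_t^\circ .
\]
Note that $0\le\theta_t\le n$, that $\max_x\theta_t(x)$ is nonincreasing, and that $W_t$ is a column sum of $M_t$.

By passing to subsequences, it suffices to treat the cases $\gamma\to0$ and $\inf\gamma>0$. In the first case, $\|h_t\|_2$ becomes small at about time $t_*$, and a second moment argument gives the matching lower bound. In the second case, we assume only that $d(t)$ is bounded away from $1$. This forces a large family of statistics of $h_t$ to have small mean, since otherwise we could build a starting point from which the distance is near $1$. We deduce that $\|h_t\|_\infty$ is small slightly later, and then apply \eqref{EqKernel} to two independent copies of the scale process. The combination of a supremum bound with \eqref{EqKernel} appears in \cite{JM}, where both steps use the structure of the complete graph.

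The next lemma converts the results back to discrete time.

\begin{lemma}[Discrete Time]\label{LemDiscrete}
Let $k=nt/2\to\infty$. If $\liminf d(t)>\epsilon$, then $\tau(\epsilon)\ge(1-o(1))k$. If $d(t)\to0$, then $\tau(\epsilon)\le(1+o(1))k$.
\end{lemma}

\begin{proof}
The law at time $t$ is $\sum_ip_i\mathsf P^i(\eta,\cdot)$, where the Poisson weights $p_i$ concentrate on $|i-k|\le k^{0.55}$. This gives the first claim. For the second, choose measures $a_i\le p_i\mathsf P^i(\eta,\cdot)$, for $i$ in this range, whose sum is at most $\mu$ and has mass $1-o(1)$. The density of $a_i$ has $L^2(\mu)$ norm at most $\sqrt{p_i}$, and $\sum_i\sqrt{p_i}=O(k^{0.275})$.

Put $j=\lceil k^{0.9}\rceil$ and $k'=\lceil k\rceil+j$. Since $\mathsf P$ is an average of orthogonal projections of $L^2(\mu)$, its spectrum lies in $[0,1]$, and so $\|\mathsf P^{k'-i}-\mathsf P^j\|=O(k^{-0.35})$. Hence $\sum_ia_i\mathsf P^{k'-i}$ and $\sum_ia_i\mathsf P^j$ are within $o(1)$ of each other. The former is within $o(1)$ of $\mathsf P^{k'}(\eta,\cdot)$, and the latter is within $o(1)$ of $\mu$.
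\end{proof}

\section{Contraction for the Scale Process}

For a fixed vector $v$, let
\[
Q(t)=\E\|(M_tv)^\circ\|_2^2,\qquad D(t)=\E\ip{M_tv}{(I-K)M_tv}.
\]
The contraction in the following lemma is due to Kim, Quattropani and Sau \cite{KQS}.

\begin{lemma}[$L^2$ Contraction]\label{LemL2}
We have $Q'\le-D/3\le-\gamma Q/3$, and
\[
\E\sup_{t\ge s}\bigl(\overline{M_tv}-\overline{M_sv}\bigr)^2\le4Q(s)/n^2 .
\]
\end{lemma}

\begin{proof}
An update on $xy$ changes $\|v\|_2^2$ by $-(v_x-v_y)^2/3$ on average. It changes $\bar v$ by $(2U-1)(v_x-v_y)/n$. So $Q'=-\frac{n+1}{3n}D$, and $\overline{M_tv}$ is a martingale whose variance grows at rate $D/(3n^2)\le-Q'/n^2$. Apply Doob's inequality.
\end{proof}

\begin{lemma}[Sharp Contraction for Small Gaps]\label{LemSharp}
Suppose $\gamma\to0$, and fix $\delta\in(0,1)$. Let $\lambda\in[\gamma,2\gamma]$ and $\lambda'=(1-\delta)\lambda$. If $b(r)^2\le e^{-\lambda r}$ and $\|P_rv^\circ\|_2^2\le Ae^{-\lambda r}$ for all $r\le t$, then
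\[
e^{\lambda't}Q(t)+\int_0^te^{\lambda's}D(s)\,ds\le C_\delta A .
\]
\end{lemma}

\begin{proof}
Let $f=(P_{2r}\delta_o)^\circ$. Apply the Mader--Watkins theorem to the level sets of $f_+^2$, and then use Cauchy--Schwarz:
\[
b(r)^4=f(o)^2\le\frac1m\sum_{xy\in E}|f_+(x)^2-f_+(y)^2|\le\sqrt{2\ip f{(I-K)f}}\,\|f\|_2\le r^{-1/2}.
\]
The last step uses $\lambda_je^{-2\lambda_jr}\le1/(2r)$. By dominated convergence,
\[
\lambda\int_0^te^{\lambda'r}b(r)^2\,dr\le\int_0^\infty\min\bigl(e^{-\delta x},e^x(\lambda/x)^{1/4}\bigr)\,dx=o(1).
\]
The process $r\mapsto(P_{s-r}M_rv)^\circ$ is a martingale, so \eqref{EqJump} gives
\[
Q(s)\le Ae^{-\lambda s}+\int_0^sD(r)b(s-r)^2\,dr.
\]
Let $\mathcal I$ be the integral in the statement. By Lemma \ref{LemL2},
\[
e^{\lambda't}Q(t)+\mathcal I/3\le Q(0)+\lambda'\int_0^te^{\lambda's}Q(s)\,ds\le A+A/\delta+o(\mathcal I).\qedhere
\]
\end{proof}

\section{Upper Bounds from Arbitrary Starting Points}\label{SecUpper}

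We now show that the law from any starting point is close to a mixture of the measures $\mu_v$. The first step controls the effect of dividing by $W_t$, which may be small.

\begin{lemma}[Normalization]\label{LemNorm}
For every gauge $N$,
\[
\E N(\theta_t/W_t)\preceq\E N(\theta_t)+\E\|h_t\|_\infty+n^{-1/2}.
\]
\end{lemma}

\begin{proof}
Since $N(\theta_t/W_t)\le n$, we may ignore events of negligible probability. In \eqref{EqConstruction}, put $z=\xi^0_o$, $\rho=F(o,\cdot)$ and $\zeta=\xi-z\rho$. Then $z$ is independent of $(\rho,\zeta)$, and $\theta_t$ is realized as $\theta=nz\rho/(z\rho+\zeta)$. Its average $W$ satisfies $z\le W\max_x\xi_x$. So we may assume $\ell^{-2}\le W\le\ell^2$ when $z\ge1$, which settles that case.

When $z<1$, replace $z$ by an independent uniform $z'\in[1,2]$ to obtain $\theta'$, $W'$ and $h'=\theta'-W'$. The law of $(z',\rho,\zeta)$ is at most $e^2$ times that of $(z,\rho,\zeta)$. It therefore suffices to bound $N(\theta/W)$ in terms of the primed variables, assuming $\ell^{-2}\le W'\le\ell^2$. If $\|\theta'\|_\infty>n/2$, then $N(\theta/W)\le n\le3\|h'\|_\infty$. Otherwise
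\[
\theta'\le\frac{z'}z\,\theta=\frac{\theta'}{1-(1-z/z')\theta'/n}\le\theta'+\frac{2\theta'^2}n ,
\]
so $N(\theta/W)\le(N(\theta')+2\|\theta'^2\|_2/n)/W'$. Finally,
\[
\|\theta'^2\|_2/n\le\|\theta'\|_\infty^{3/2}(W'/n)^{1/2}\preceq\|h'\|_\infty+n^{-1/2}.\qedhere
\]
\end{proof}

\begin{lemma}[Change of Variables]\label{LemJacobian}
Let $\eta\in\Delta$. Let $u^y\ge-1$, $y\in V$, be fixed vectors of mean zero with $\beta:=\sum_y\eta_y\|u^y\|_\infty\le\ell^{-10}$, and put $H=\sum_y\eta_yu^y$. For $\xi\sim\mu$, define
\[
a_y=\ip\xi{1+u^y},\qquad\rho^y=\xi(1+u^y)/a_y,\qquad\Phi=\sum_y\eta_y\rho^y .
\]
Then the law of $\Phi$ is within $o(1)$ of $\mu_{1+H}$ in total variation, uniformly in these data.
\end{lemma}

\begin{proof}
Let $\Psi$ be $\Phi/(1+H)$, normalized to lie in $\Delta$. We must show that $\Psi$ is nearly uniform. It suffices to show that $\xi\mapsto\Psi$ is injective on the interior of $\Delta$ and has Jacobian at least $1-o(1)$ with high probability.

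As a function of $v=\log\xi$, $\Phi$ is the gradient of $\sum_y\eta_y\log\ip{e^v}{1+u^y}$. This function is strictly convex modulo constants, because $1+u^y$ is positive for some $y$ with $\eta_y>0$. Injectivity follows. Its Hessian is
\[
\diag(\Phi)-\Phi^{\otimes2}-\sum_y\eta_y(\rho^y-\Phi)^{\otimes2}.
\]
For a probability vector $p$, the principal minors of order $n-1$ of $\diag(p)-p^{\otimes2}$ equal $\prod_xp_x$. Also, $\Phi\mapsto\Psi$ is a translation in logarithmic coordinates. So the Jacobian of $\xi\mapsto\Psi$ is
\[
\det(I-\mathsf B)\prod_x\frac{\Psi_x}{\xi_x},\qquad\mathsf B=\sum_y\eta_y\Bigl(\frac{\rho^y-\Phi}{\sqrt\Phi}\Bigr)^{\otimes2},
\]
and $\det(I-\mathsf B)\ge1-\tr\mathsf B$.

Let $G$ be the event that $\min_x\xi_x\ge n^{-3}$ and that $|\ip{n\xi-1}w|\le\ell^2\|w\|_2$ for all $w$ of the form $u^y$ or $u^y/(1+H)$. It has high probability, by Bernstein's inequality for exponential variables. Jensen's inequality gives
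\[
\E[1/a_y;G]\le\frac1n\sum_x(1+u^y_x)\,\E[1/(n\xi_x);G]\le3\ell ,
\]
and hence $\E[|1/a_y-1|;G]\le3\ell^3\|u^y\|_2/n$.

The terms with $\|u^y\|_\infty\le1/2$ show that $\Phi\ge\xi/6$. Since $\Phi$ is the mean of the $\rho^y$,
\[
\tr\mathsf B\le6\sum_y\eta_y\sum_x\frac{(\rho^y_x-\xi_x)^2}{\xi_x}\le6\sum_y\eta_y\Bigl(\max_x\frac{\rho^y_x}{\xi_x}-1\Bigr)\le12\sum_y\eta_y\frac{\|u^y\|_\infty}{a_y}.
\]
Thus $\E[\tr\mathsf B;G]\le36\ell\beta=o(1)$.

Next put $c=\sum_y\eta_y/a_y$, which is at least $1/2$. Then $\Psi$ is proportional to $\xi(1+g)$, where
\[
g=\frac1c\sum_y\eta_y\Bigl(\frac1{a_y}-c\Bigr)\frac{u^y}{1+H}.
\]
Let $Z=\sum_y\eta_y|1/a_y-c|\,\|u^y\|_2$. Since $\|u^y\|_1\le2n$,
\[
\E[Z;G]\le6\ell^3\sum_y\eta_y\|u^y\|_2^2/n\le12\ell^3\beta .
\]
On $G$ we have $\|g\|_2\le4Z$ and $|\ip{n\xi-1}g|\le4\ell^2Z$. So, with high probability,
\[
\log\prod_x\frac{\Psi_x}{\xi_x}\ge-\ip{n\xi-1}g-\|g\|_2^2=-o(1).\qedhere
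\]
\end{proof}

Suppose that $\E\|h_t\|_\infty\le\ell^{-B}$ for every fixed $B$. For a starting point $\eta$, define
\begin{equation}\label{EqH}
H=\sum_y\eta_y\bigl(M_t\delta_y/\overline{M_t\delta_y}-1\bigr).
\end{equation}
Lemmas \ref{LemScale}, \ref{LemNorm} and \ref{LemJacobian} show, uniformly in $\eta$, that the state $X_t$ of the sampler satisfies
\begin{equation}\label{EqMixture}
\|\mathcal L(X_t)-\E\mu_{1+H}\|_{TV}\to0 .
\end{equation}
If $\E\|h_t\|_2^2\le n^{-\delta}$ for a fixed $\delta>0$, then $\E\|H\|_2\to0$ by Lemma \ref{LemNorm}, and so $d(t)\to0$ by \eqref{EqKernel}.

Lemma \ref{LemL2} gives $\E\|h_t\|_2^2\le n^2e^{-\gamma t/3}$. Hence $d((6+3\delta)\ell/\gamma)\to0$, which proves the upper bound in Theorem \ref{ThmCutoff}.

Now suppose $\gamma\to0$, and put $\lambda=2\ell/t_*$. Log-convexity gives $b(r)^2\le e^{-\lambda r}$ for $r\le t_*$. So Lemma \ref{LemSharp}, with $A=n^2$, gives $\E\|h_{t_*}\|_2^2\le C_\delta n^{2\delta}$. By Lemma \ref{LemL2}, $d(t_*+9\delta\ell/\gamma)\to0$. This proves the upper bound in Theorem \ref{ThmLocation}.

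\section{Lower Bounds by Superposition}

We use two kinds of gauge. A \textit{linear gauge} has the form $N(v)=\max_{x\in V}|\ip{w_x}v|$, where the $w_x$ are unit vectors of mean zero. For even $k\ge2$, let $\mathcal C_k$ be the set of tensors of Euclidean norm at most $1$ in the closed convex cone generated by $\{w^{\otimes k}:w\in\mathbb R^V\}$. A \textit{polynomial gauge} is a maximum of at most $n^2$ functions
\[
v\longmapsto k^{-1/2}\ip{\mathsf T}{(v^\circ)^{\otimes k}}^{1/k},\qquad\mathsf T\in\mathcal C_k ,
\]
where $k$ may vary from term to term. These are gauges by Minkowski's inequality.

\begin{lemma}[Distinguishing Statistics]\label{LemTest}
Let $N$ be a linear or polynomial gauge. There is $\varphi:\Delta\to[0,1]$ such that $\mu(\varphi)=o(1)$, while $\mu_{1+h}(\varphi)=1-o(1)$ uniformly over mean-zero $h\ge-1$ with $N(h)\ge\ell^6$. In the polynomial case we also require $\|h\|_\infty\le1/\ell$.
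\end{lemma}

\begin{proof}
In the linear case, test whether $N(n\eta)>\ell^2$. Under $\mu$ this has negligible probability. Under $\mu_{1+h}$, some $\ip{w_x}{(1+h)\xi}$ is a log-concave variable whose mean has absolute value at least $\ell^6$. Either its standard deviation is at most $\ell^5$, or its density is at most $\ell^{-5}$. In both cases its absolute value exceeds $\ell^4$ with high probability. The normalizing sum is at most $n\ell$ with high probability, so the test succeeds.

In the polynomial case, it suffices to distinguish $\nu_h$ from $\nu_0$. Indeed, under $\nu_h$ the total mass given the normalized vector is $\mathrm{Gamma}(n)$ with rate $\ip1\xi/\ip{1+h}\xi$. This rate is $1+o(n^{-1/2})$ in probability. So multiplying a sample of $\mu_{1+h}$ by an independent $\mathrm{Gamma}(n)$ variable gives $\nu_h$, up to $o(1)$ in total variation.

Fix one term $(k,\mathsf T)$, and write $\ip{\mathsf T}{h^{\otimes k}}=\sum_\alpha c_\alpha h^\alpha$. Then $\sum c_\alpha^2\le k!$. Let $\mathsf L_j$ be the orthonormal Laguerre polynomials, with signs chosen so that $\E\mathsf L_j((1+s)\xi_x)=s^j$. The polynomial $p=\sum_\alpha c_\alpha\bigotimes_x\mathsf L_{\alpha_x}$ satisfies
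\[
\nu_h(p)=\ip{\mathsf T}{h^{\otimes k}},\qquad\|p\|_{L^2(\nu_0)}\le k^{k/2}.
\]
Write each exponential variable as half the sum of two squared Gaussians. Then $p$ becomes a polynomial of degree at most $2k$ on $\mathbb R^{2n}$. Define $p^*(z)=\sup\{|p(z')|:\|z'-z\|_2\le\ell\sqrt k\}$. This is invariant under rotations of each pair of coordinates, so it is a function of the exponential variables. We test whether $p^*\ge(\ell^5\sqrt k)^k$ for some term.

Gaussian hypercontractivity \cite{Janson} gives $\|f\|_q\le(q-1)^k\|f\|_2$ for $q\ge2$ and Hilbert-valued polynomials $f$ of degree at most $2k$. Under $\nu_0$, the Hermite expansion gives $\|\nabla^jp\|_2\le(2k)^{j/2}\|p\|_2$. Taking $q=\ell^2$ and using Taylor's formula,
\[
\|p^*\|_q\le\ell^{2k}k^{k/2}\sum_{j\le2k}\frac{(\sqrt2\,\ell k)^j}{j!}\le(4\ell^4\sqrt k)^k .
\]
By Markov's inequality and a union bound, the test has negligible probability under $\nu_0$.

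Under $\nu_h$, some term has $\nu_h(p)\ge(\ell^6\sqrt k)^k$. By hypercontractivity with $q=4$ and the Paley--Zygmund inequality, the set $\{|p|\ge(\ell^5\sqrt k)^k\}$ has probability at least $e^{-5k}$. If a set has standard Gaussian measure $a$, the complement of its $r$-neighborhood has measure at most $e^{-r^2/4}/a$ \cite{Ledoux}. Our Gaussians have variances at most $2$, so the test fails with probability at most $e^{5k-\ell^2k/8}=o(1)$.
\end{proof}

For a gauge $N$ and a time $t$, put
\[
\Sigma=\sum_yN(M_t\delta_y).
\]
This sum may be dominated by a small random set of vertices $y$. A heavy-tailed starting point detects it even so.

\begin{lemma}[Superposition]\label{LemSuper}
Let $N$ be a linear gauge, or let $N$ be a polynomial gauge and suppose $\E\|h_t\|_\infty\le\ell^{-4}$. If $\Sigma\ge\ell^{11}$ with high probability, then $d(t)\to1$.
\end{lemma}

\begin{proof}
Let $v_y=(1+U'_y)/U_y$, with all $U_y,U'_y$ independent and uniform on $[0,1]$. Start the sampler from $\E\mu_v$. With high probability, $\bar v\le\ell^2$ and $1\le\overline{M_tv}\le\ell^3$. In the polynomial case, Markov's inequality also gives $\|(M_tv)^\circ\|_\infty\le1/\ell$ with high probability.

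Given $M_t$, the probability that $N(M_t\delta_y)/U_y<\Sigma/\ell$ for all $y$ is
\[
\prod_y\bigl(1-\ell N(M_t\delta_y)/\Sigma\bigr)_+\le e^{-\ell}.
\]
Otherwise, pick $y$ for which the inequality fails, and condition on everything except $U'_y$. By the triangle inequality, the values of $U'_y$ for which $N(M_tv)\le\Sigma/\ell^2$ form a set of diameter at most $2/\ell$. Hence $N(M_tv/\overline{M_tv})\ge\ell^6$ with high probability. Apply Lemmas \ref{LemScale} and \ref{LemTest}.
\end{proof}

We can now prove the lower bound in Theorem \ref{ThmLocation}, by a matrix version of Wilson's eigenfunction method \cite{Wilson}. Suppose $\gamma\to0$ and let $t=(1-\delta)t_*$. By the definition of $t_*$, some $k$ satisfies $ke^{-\lambda_{k+1}t_*}\ge1/(2n\ell)$. Put $\Lambda=\lambda_{k+1}$, and let $\Pi$ be the spectral projection of $I-K$ onto $(0,\Lambda]$. We may increase $k$ to the rank of $\Pi$. Then $\|\Pi\delta_y\|_2^2=k/n$ by transitivity.

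The variable $Y=\tr(\Pi M_t)$ has mean at least $ke^{-\Lambda t/2}$. Its Doob martingale is $\tr(\Pi P_{t-s}M_s)$. By \eqref{EqJump}, the squared jump of this martingale at an update on $xy$ is at most
\[
\frac kn\,e^{-\gamma(t-s)}\,\|(\delta_x-\delta_y)^{\top}M_{s-}\Pi\|_2^2 .
\]
Apply Lemma \ref{LemSharp} with $\lambda=\gamma$ to each vector of an orthonormal basis of the range of $\Pi$. This gives $\Var Y\le C_\delta k^2n^{-1}e^{-(1-\delta)\gamma t}$. Since $\Lambda t_*\le(2+o(1))\ell$ and $\gamma t_*\ge\ell$,
\[
\Var Y/(\E Y)^2\le n^{-\delta^2+o(1)} .
\]
For the linear gauge with $w_y=\sqrt{n/k}\,\Pi\delta_y$, we conclude that with high probability
\[
\Sigma\ge\sqrt{n/k}\,Y\ge\tfrac12\sqrt{nke^{-\Lambda t}}\ge n^{\delta/2-o(1)} .
\]
So $d(t)\to1$. With Lemma \ref{LemDiscrete}, this completes the proof of Theorem \ref{ThmLocation}.

For expanders we need to control $\Sigma$ from its first moment alone. The key fact is that the rows of $M_s$ sum to $1$, so few columns can be large at any one vertex. The argument is in the spirit of the revealment method of Schramm and Steif \cite{SS}.

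\begin{lemma}[First Moments Are Typical]\label{LemTypical}
Let $t\le\ell^2$ and let $N$ be any gauge. If $\E\Sigma\ge\ell^7$, then $\Sigma\ge\E\Sigma/\ell^2$ with high probability.
\end{lemma}

\begin{proof}
Put $Y_y=nN(M_t\delta_y)\le n^{3/2}$. By dyadic decomposition, there is $a\in[1,n^{3/2}]$ such that $q=\frac1n\sum_y\PP[Y_y\ge a]$ satisfies $aq\ge\E\Sigma/(3\ell)$. Define
\[
f_y=\min\bigl(1,e^{\ell^2(Y_y/a-1)}\bigr),\qquad f=\frac1n\sum_yf_y .
\]
Then $\E f\ge q\ge n^{-3/2}$ and $f\le2\Sigma/a+e^{-\ell^2/2}$. It therefore suffices to prove $\Var f=o((\E f)^2)$.

Let $\omega$ be the Poisson process of updates $z=(s,xx',U)$ up to time $t$, with intensity $dz$ and filtration $\mathcal F_s$. Write $\nabla_zF=F(\omega+\delta_z)-F(\omega)$. The Poisson martingale representation \cite{LP} gives, for bounded $F$,
\[
\Var F=\E\int\E[\nabla_zF\mid\mathcal F_{s-}]^2\,dz .
\]
Put $L=a/\ell^5$. Call $y$ \textit{high} at $z$ if $nM_{s-}(x,y)$ or $nM_{s-}(x',y)$ exceeds $L$, and \textit{low} otherwise. This property is determined by $\mathcal F_{s-}$, and at most $2n/L$ vertices are high. Cauchy--Schwarz for the high vertices and Jensen's inequality for the low ones give
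\begin{equation}\label{EqHighLow}
\Var f\le\frac4{Ln}\sum_y\Var f_y+2\,\E\int\Bigl(\frac1n\sum_{y\text{ low}}\nabla_zf_y\Bigr)^2dz .
\end{equation}
The first term is at most $4\E f/L\le4\ell^5(\E f)^2/(aq)=o((\E f)^2)$.

For the second term, let $g^y$ be a subgradient of $N$ at $M_t\delta_y$, viewed as a row vector. Then $\|g^y\|_2\le1$. Put
\[
G_y(z)=|(g^yM_{s,t})_x|+|(g^yM_{s,t})_{x'}| .
\]
Suppose $y$ is low at $z$. By convexity and \eqref{EqJump}, adding $z$ to $\omega$, or deleting it from $\omega$, decreases $Y_y$ by at most $LG_y(z)$. It therefore decreases $f_y$ by at most $\ell^{-3}f_yG_y(z)$.

Split $\nabla_zf_y$ into its positive and negative parts. The Mecke formula
\[
\E\int F(z,\omega+\delta_z)\,dz=\E\int F(z,\omega)\,\omega(dz)
\]
turns increases under addition into decreases under deletion. By Minkowski's inequality, the second term of \eqref{EqHighLow} is then at most
\[
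2\ell^{-6}\,\E\Bigl[f^2\max_y\int G_y(z)^2\,(dz+\omega(dz))\Bigr].
\]
When all column sums are at most $\ell^2$, Cauchy--Schwarz gives
\[
G_y(z)^2\le2\ell^2\sum_w(g^y_w)^2\psi_w(z),\qquad\psi_w(z)=M_{s,t}(w,x)+M_{s,t}(w,x').
\]
Here $0\le\psi_w\le1$ and $\int\psi_w\,dz=t$. Since $\psi_w$ is predictable in reversed time, the exponential martingale gives $\E\exp(\int\psi_w\,d\omega)\le e^{(e-1)t}$. So $\int\psi_w\,d\omega\le3\ell^2$ for all $w$, except with negligible probability. The exceptional events contribute a negligible amount, because $G_y^2\le4n$ always. Thus the second term of \eqref{EqHighLow} is at most $16\ell^{-2}\E f^2$ plus a negligible error, as required.
\end{proof}

\section{Contraction and Expanders}\label{SecExpander}

In this section and the next we assume that, for some fixed $\epsilon>0$,
\begin{equation}\label{EqStanding}
\inf\gamma>0,\qquad t=O(\ell),\qquad d(t)\le1-\epsilon .
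\end{equation}
At any time $O(\ell)$ which is at least $t$, Lemmas \ref{LemSuper} and \ref{LemTypical} give
\begin{equation}\label{EqFirstMoment}
\E\Sigma\le\ell^{13},
\end{equation}
uniformly over the gauges allowed in Lemma \ref{LemSuper}. This applies to the linear gauges $N_r(v)=\|P_rv^\circ\|_\infty/b(r)$, which are invariant under automorphisms. By Jensen's inequality,
\begin{equation}\label{EqMean}
nb(t)=N_t(\E\theta_t)\le\E N_t(\theta_t)\le\ell^{13}.
\end{equation}
Together with \eqref{EqHeat}, this implies
\begin{equation}\label{EqTimeLower}
t\ge t_*-O(\log\ell),\qquad t\ge(2-o(1))\ell .
\end{equation}
The goal of this section is the following estimate.

\begin{prop}[$L^\infty$ Contraction]\label{PropSup}
Fix $\kappa>0$ and let $T=\lceil t+\kappa\ell\rceil$. Then $\E\|h_T\|_\infty\le\ell^{-B}$ for every fixed $B$.
\end{prop}

We need three lemmas. The first concerns arrays $\phi=(\phi_\alpha)_{\alpha\in\mathbb N^V}$, with norm $\|\phi\|^2=\sum_\alpha\phi_\alpha^2$. For an edge $e=xy$, a \textit{fiber} is a set of indices obtained by fixing $\alpha_x+\alpha_y$ and all other coordinates. Let $\Pi_e$ be the orthogonal projection which averages over fibers. We have
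\[
\E\bigl(Uv_x+(1-U)v_y\bigr)^j=\frac1{j+1}\sum_{i=0}^jv_x^iv_y^{j-i}.
\]
So an update of the scale process on $e$ acts by $\Pi_e$, both on coefficients of polynomials and on arrays of moments. This is the particle system of \cite{KMP}. Define
\[
\mathcal E(\phi)=\frac1m\sum_e\|\phi-\Pi_e\phi\|^2,\qquad(S_x\phi)_\alpha=\phi_{\alpha+\delta_x}.
\]
If $\#\alpha$ is the number of nonzero entries of $\alpha$, then $\sum_x\|S_x\phi\|^2=\sum_\alpha(\#\alpha)\phi_\alpha^2$.

\begin{lemma}[Comparison]\label{LemShift}
For every square-summable $\phi$,
\[
\mathcal E(\phi)\ge\frac\gamma4\Bigl(\sum_x\|S_x\phi\|^2-\frac1n\Bigl\|\sum_xS_x\phi\Bigr\|^2\Bigr).
\]
\end{lemma}

\begin{proof}
Since $(S_x-S_y)\Pi_{xy}=0$, we have $\|S_x\phi-S_y\phi\|\le2\|\phi-\Pi_{xy}\phi\|$. Apply the Poincar\'e inequality for $K$ to $x\mapsto S_x\phi$.
\end{proof}

A vertex receives no update in time $s$ with probability $e^{-s}$. The next lemma says that there is essentially no more likely way for a row of $M_s$ to stay concentrated.

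\begin{lemma}[Spreading]\label{LemSpread}
Let $L$ be a fixed positive power of $\ell$. Uniformly for $s=O(\ell)$,
\[
\PP\bigl[\max_yM_s(x,y)>1/L\bigr]\le n^{o(1)}e^{-s}.
\]
\end{lemma}

\begin{proof}
Fix a large integer $J$, and then an even integer $k$ which is large in terms of $J$. Let $\phi$ be the coefficient array of a homogeneous polynomial of degree $k$ which is invariant under adding constants to its argument. Then $\sum_x(\alpha_x+1)\phi_{\alpha+\delta_x}=0$ for every $\alpha$. By Cauchy--Schwarz, $\|\sum_xS_x\phi\|^2\le k^2\sum_x\|S_x\phi\|^2$. For $n\ge2k^2$, Lemma \ref{LemShift} therefore gives
\begin{equation}\label{EqSupport}
\sum_\alpha(\#\alpha)\phi_\alpha^2\le8\,\mathcal E(\phi)/\gamma .
\end{equation}

For $e=xy$, let $\chi_e$ be multiplication by the indicator of
\[
\max(\alpha_x,\alpha_y)\ge J^2\bigl(\min(\alpha_x,\alpha_y)+1\bigr).
\]
This condition holds on at most a fraction $2/J^2$ of any fiber. Since $\Pi_e$ and $\chi_e$ are orthogonal projections, $\|\Pi_e+\chi_e\|\le1+\|\Pi_e\chi_e\|\le1+2/J$. Working fiber by fiber, we obtain the inequality of quadratic forms
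\[
I-\Pi_e\ge\chi_e-\tfrac2J\,\mathbf 1_{\alpha_x+\alpha_y>0}.
\]
Suppose $|\alpha|=k$ and $\#\alpha\le J$, and order the entries of $\alpha$ decreasingly. Since $k$ is large, $\alpha_{(i)}\ge J^2(\alpha_{(i+1)}+1)$ for some $i\le J$. Then $\chi_e(\alpha)=1$ for every edge leaving the set of the $i$ largest entries, and there are at least $m$ such edges. Hence $\frac1m\sum_e\chi_e(\alpha)\ge1-\#\alpha/J$ whenever $|\alpha|=k$. Summing over edges and using \eqref{EqSupport},
\[
\mathcal E(\phi)\ge\|\phi\|^2-\frac3J\sum_\alpha(\#\alpha)\phi_\alpha^2\ge\|\phi\|^2-\frac{24}{\gamma J}\,\mathcal E(\phi).
\]
For any fixed $\delta>0$, we can thus choose $J$ and $k$ so that $\mathcal E(\phi)\ge(1-\delta)\|\phi\|^2$.

Apply this to $q_s(v)=\E\sum_x\bigl((M_sv)^\circ_x\bigr)^k$, which belongs to the above class for every $s$. We get $\|q_s\|\le e^{-(1-\delta)s}\|q_0\|$. The coefficient norm is the $L^2$ norm on the torus $|v_x|=1$. There $|\bar v|\le1$, and each power sum $\sum_xv_x^j$ with $j\ge1$ has norm $\sqrt n$. The binomial expansion, with $n\bar v^k=\bar v^{k-1}\sum_xv_x$, gives $\|q_0\|\le2^k\sqrt n$. The coefficient of $v_y^k$ in $q_s$ is $q_s(\delta_y)$, which does not depend on $y$. Therefore
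\[
\E\sum_x\bigl(M_s(x,y)-\overline{M_s\delta_y}\bigr)^k\le2^ke^{-(1-\delta)s}.
\]
By Markov's inequality and the bound on column sums, $\sum_x\PP[M_s(x,y)>1/L]$ is at most $(4L)^ke^{-(1-\delta)s}$ plus a negligible error. By transitivity, the sum over $y$ with $x$ fixed has the same value. Since $\delta$ is arbitrary, the lemma follows.
\end{proof}

\begin{lemma}[Earlier Peaks]\label{LemPeak}
For $s\le t$ we have $b(t-s)\,\E\|h_s\|_\infty\preceq1$.
\end{lemma}

\begin{proof}
Put $r=t-s$. The process $Y_{s'}=N_r(P_{t+1-s'}\theta_{s'})$, $s'\le t+1$, is a submartingale with values in $[0,n^{3/2}]$. By \eqref{EqFirstMoment}, $\E Y_{t+1}\le\ell^{13}$. Integrating Doob's maximal inequality gives $\E\sup Y\preceq1$.

For any $v$, write $v^\circ=P_{r_0}v^\circ+\frac12\int_0^{r_0}P_{r'}(I-K)v\,dr'$ with $r_0=2\ell/\gamma$. This shows $\|v^\circ\|_\infty\preceq\|(I-K)v\|_\infty$. So, given $\mathcal F_s$, we can choose $x$ with
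\[
\|h_s\|_\infty\preceq\frac1m\sum_{y\sim x}|\theta_s(x)-\theta_s(y)| .
\]
For $y\sim x$, consider the event that the first update after time $s$ touching $x$ or $y$ is on $xy$, occurs by time $s+1$, and has $U\le1/4$ in \eqref{EqJump}. These events are disjoint, and each has probability at least $e^{-2}/(4m)$.

We have $|P_{2r'}(x,y)-1/n|\le b(r')^2$ for all $r'$. So, on the event for $y$, evaluation at $x$ shows that $P_{t+1-s'}\theta_{s'}$ has a jump whose $N_r$-size is at least
\[
\tfrac12\,|\theta_s(x)-\theta_s(y)|\;b(r+\tfrac12)^2/b(r).
\]
This is at most $2\sup Y$. Sum over $y$, take expectations and use \eqref{EqHeat}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PropSup}]
Let $L=\ell^B$ with $B$ large and fixed. It suffices to show $\E\|h_T\|_\infty\preceq1/L$.

\textit{Step 1: running each row backwards.}
For each $x$, let $\sigma_x$ be the least integer $j\le T$ with $\max_yM_{T-j,T}(x,y)\le L^{-10}$, or $T$ if there is none. Lemma \ref{LemSpread} gives $\PP[\sigma_x\ge j]\le n^{o(1)}e^{-j}$. Put
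\[
\rho^x=M_{T-\sigma_x,T}(x,\cdot),\qquad\tilde h(x)=\ip{\rho^x}{h_{T-\sigma_x}}=\theta_T(x)-W_{T-\sigma_x}.
\]
Except with probability $n^{-1/2+o(1)}$, all $\sigma_x$ are at most $3\ell/2$. In that case $T-\sigma_x\ge\ell/3$ by \eqref{EqTimeLower}. Lemma \ref{LemL2} and the bound on column sums give $\E\|h_T-\tilde h\|_\infty\le n^{-c}$ for some fixed $c>0$. By summing over dyadic $a$, it is now enough to prove
\begin{equation}\label{EqTail}
\PP[\|\tilde h\|_\infty\ge a]\preceq1/A\qquad\text{for }1/L\le a\le n,\text{ where }A=aL^2 .
\end{equation}

\textit{Step 2: counting high vertices.}
Let $u$ range over the powers of two in $[2A,n]$. Define $r_u$ by $ub(r_u)=A$. By \eqref{EqMean}, $t_u=t-r_u$ is nonnegative. Lemma \ref{LemPeak} and the bound on column sums give $\PP[\max\theta_{t_u}\ge u]\preceq1/A$.

Among $c$ given vertices, let $F$ be the number which receive no update during a period of length $s$. Then $\E F=ce^{-s}$ and
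\[
\Var F\le\E F+cme^{-2s}(e^{s/m}-1)\le2\,\E F.
\]
Hence $\PP[F\ge1]\ge\frac13\min(1,ce^{-s})$. Let $c_u(s)$ be the number of $y$ with $\theta_s(y)\ge u$. The strong Markov property, together with the monotonicity of $\max\theta_s$, shows that every bounded stopping time $s$ satisfies
\[
\E\min\bigl(1,c_u(s)e^{s-t_u}\bigr)\le3\,\PP[\max\theta_{t_u}\ge u]\preceq1/A .
\]
Let $\zeta$ be the first time $s$ at which $W_s>\ell^2$, or $c_u(s)>e^{t_u-s}$ for some $u$. We obtain
\begin{equation}\label{EqCounts}
\PP[\zeta\le T]\preceq1/A,\qquad\E[c_u(s);s<\zeta]\preceq e^{t_u-s}/A .
\end{equation}

\textit{Step 3: a martingale.}
Fix $x$, and condition on $\sigma_x=j$ and on $\rho^x$. This reveals nothing about the updates before time $T-j$. For $s\le T-j$, put
\[
r=T-j-s,\qquad g^x_s=(P_r\rho^x)^\circ,\qquad Z_s=\ip{g^x_s}{\theta_s}.
\]
Then $Z$ is a martingale ending at $\tilde h(x)$. Since $\|g^x_s\|_2\le b(r)$, transitivity gives, for each $y$,
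\begin{equation}\label{EqTransport}
\sum_x\E[g^x_s(y)^2;\sigma_x=j]=\E[\|g^y_s\|_2^2;\sigma_y=j]\le n^{o(1)}e^{-j}b(r)^2 .
\end{equation}
As $Z_0=ng_0^x(o)$, it follows from \eqref{EqHeat} and \eqref{EqMean} that
\[
\sum_x\PP[|Z_0|\ge a/2]\le n^{o(1)}a^{-2}n^2b(T)^2\le n^{-\gamma\kappa+o(1)}/A .
\]

An update on $yz$ at time $s$ changes $Z$ by at most
\[
J_s(yz)=\max\bigl(\theta_{s-}(y),\theta_{s-}(z)\bigr)\,\max\bigl(|g^x_s(y)|,|g^x_s(z)|\bigr).
\]
Write $Z-Z_0=Z^{\rm sm}+Z^{\rm la}$, where the two terms are the compensated sums of the jumps with $J_s\le aL^{-3}$ and $J_s>aL^{-3}$ respectively. Stop both at the earlier of $\zeta$ and the first time that $|Z|\ge a$. To prove \eqref{EqTail}, it remains to bound the probability, summed over $x$, that either stopped martingale ends with absolute value at least $a/4$.

\textit{Step 4: small jumps.}
Before stopping, $\ip{P_r\rho^x}{\theta_s}=Z_s+W_s\le a+\ell^2$. For almost every $s$,
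\[
\frac1m\sum_{yz\in E}J_s(yz)\le\ip{(I+K)P_r\rho^x}{\theta_s}+2W_s .
\]
Comparing Poisson weights in the series for $P_r$ gives $KP_r\le(2\ell^2/r)P_r$ entrywise, up to a negligible error. For $r\le1/n$ we instead bound the last display by $4n$. Its integral up to the stopping time is therefore $\preceq a+1$, and so is at most $aL^{3/2}$.

Thus $Z^{\rm sm}$ has jumps at most $c=aL^{-3}$ and predictable quadratic variation at most $v=a^2L^{-3/2}$. Freedman's inequality bounds the probability of a deviation $w$ by $2\exp(-w^2/(2v+2cw))$. For $w=a/4$ this is negligible.

\textit{Step 5: large jumps.}
We may assume $j<T$, so that $\|g^x_s\|_\infty\le\min(L^{-10},b(r))$. Suppose $J_s(yz)>aL^{-3}$, and let $u$ be the power of two such that the larger of $\theta_{s-}(y)$ and $\theta_{s-}(z)$ lies in $[u,2u)$. Then $u\ge2A$ and $b(r)>b(r_u)/(2L^5)$. By \eqref{EqHeat}, $r\le r_u+O(\log L)$, and consequently
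\[
u^2b(r)^2\le n^{o(1)}A^2e^{r_u-r}.
\]
At most $mc_u(s)$ edges correspond to a given $u$. The updates before and after time $T-j$ are independent, so \eqref{EqCounts} and \eqref{EqTransport} give
\begin{align*}
\sum_x\E(Z^{\rm la})^2&\le n^{o(1)}\sum_{j,u}\int_0^{T-j}e^{-j}\cdot A^2e^{r_u-r}\cdot\frac{e^{t_u-s}}A\,ds\\
&\le n^{o(1)}Ae^{t-T}.
\end{align*}
Here we used $j+r+s=T$ and $r_u+t_u=t$. By Chebyshev's inequality, the large jumps contribute at most $n^{-\kappa+o(1)}/A$. This proves \eqref{EqTail}.
\end{proof}

\section{Cutoff for Expanders}

\begin{prop}[Completion of Mixing]\label{PropComplete}
Under \eqref{EqStanding}, $d(t+3\kappa\ell)\to0$ for every fixed $\kappa>0$.
\end{prop}

\begin{proof}
Fix a starting point $\eta$; all estimates will be uniform in $\eta$. Let $T=\lceil t+\kappa\ell\rceil$, and define $H$ by \eqref{EqH} at time $T$. By Proposition \ref{PropSup}, \eqref{EqMixture} and Lemma \ref{LemScale}, the law at time $T+s$ is within $o(1)$ of $\E\mu_{1+H_s}$, where $H_s=M_{T,T+s}H$. We will bound the second moment \eqref{EqKernel} for a small multiple of $H$. We then show that this multiple can grow with $s$ while the second moment stays bounded.

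\textit{Step 1: truncation.}
Let $N$ be a polynomial gauge with at most $n$ terms. For each $y$, choose an automorphism taking $o$ to $y$, and let $N'$ be the maximum of the corresponding $n$ images of $N$. By Proposition \ref{PropSup}, we may apply \eqref{EqFirstMoment} to $N'$ at time $T$. This gives $\E N(\theta_T)\le\ell^{13}$, for every choice of $o$. Lemma \ref{LemNorm} then gives $\E N(H)\le\ell^C$ with $C$ absolute. It also shows that $\E\|H\|_\infty$ is smaller than every fixed power of $1/\ell$.

Put $a=\ell^{C+1}$ and $L=\ell^B$, with a large constant $B$ to be chosen. Let $\mathcal W$ be the convex set of weights $w=w(H)\in[0,1]$ which vanish when $\|H\|_\infty>L^{-3}$ and satisfy $\E w\ge1-2/\ell$. Consider
\[
\sum_{\substack{2\le k\le n\\ k\text{ even}}}\frac{\ip{\mathsf T_k}{\E[wH^{\otimes k}]}}{(2a\sqrt k)^k},\qquad w\in\mathcal W,\quad\mathsf T_k\in\mathcal C_k .
\]
Given $(\mathsf T_k)$, let $N$ be the associated gauge. The indicator of $\{N(H)\le a,\ \|H\|_\infty\le L^{-3}\}$ lies in $\mathcal W$ and makes the sum at most $1/3$. The sum is bilinear, and $\prod_k\mathcal C_k$ is compact and convex. By the minimax theorem, a single $w\in\mathcal W$ makes the sum at most $1$ for all $(\mathsf T_k)$. Since $\E[wH^{\otimes k}]$ lies in the cone defining $\mathcal C_k$,
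\begin{equation}\label{EqTensor}
\|\E[wH^{\otimes k}]\|_2\le(2a\sqrt k)^k\qquad\text{for all even }k\ge2 .
\end{equation}
For $k>n$ this follows directly from $\|H\|_2\le\sqrt n$ on $\{w>0\}$.

\textit{Step 2: the initial second moment.}
Put
\[
J=\lceil\ell/\log L\rceil,\qquad\beta=\frac\gamma{4J},\qquad z_s=\frac{e^{\beta s}}{5a\sqrt J},\qquad v_s=z_sH_s .
\]
Let $s_*$ solve $z_{s_*}=\ell$. Then $s_*\le8(C+3)\ell/(\gamma B)$, and we choose $B$ so that $s_*\le\kappa\ell$. On $\{w>0\}$ we have $\|v_s\|_\infty\le L^{-2}$ for all $s\le s_*$.

Let $w_s=w$ until the first time that $n\bar H_s^2>L^{-4}$, and $w_s=0$ from then on. Since $\bar H=0$, Lemma \ref{LemL2} gives $\E w_{s_*}\ge\E w-4L^{-2}=1-o(1)$. Let primes denote independent copies, and define
\[
\phi_s(\alpha)=\E[w_sv_s^\alpha],\qquad\mathcal Z_s=\|\phi_s\|^2=\E[w_sw'_s\,\mathcal K(v_s,v'_s)].
\]
Truncating each geometric series in $\mathcal K$ after degree $J$ changes $\mathcal K$ by a factor $1+o(1)$, because $L^{-4J}\le n^{-4}$. If all $\alpha_x\le J$, then $\alpha!\le J^{|\alpha|}$. Hence
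\[
\mathcal Z_0\le2\sum_\alpha\frac{J^{|\alpha|}}{\alpha!}\phi_0(\alpha)^2=2\,\E\bigl[ww'e^{J\ip{v_0}{v_0'}}\bigr].
\]
Using $e^x\le2\cosh x$, \eqref{EqTensor} and $k^k\le e^kk!$, we obtain
\[
\mathcal Z_0\le4\sum_{k\text{ even}}(4e/25)^k\le6 .
\]

\textit{Step 3: growth of the second moment.}
The moments evolve according to
\[
\partial_s\phi_s=\beta|\alpha|\phi_s-\frac1m\sum_e(I-\Pi_e)\phi_s-\psi_s ,
\]
where $\psi_s$ is the moment array of the nonnegative measure describing the rate at which weight is removed. Since $\mathcal K>0$, we have $\ip{\phi_s}{\psi_s}\ge0$. All series converge geometrically, so
\[
\partial_s\mathcal Z_s\le2\beta\sum_\alpha|\alpha|\phi_s(\alpha)^2-2\mathcal E(\phi_s).
\]
For $j\ge1$ we have $\|S_x^j\phi_s\|\le\|S_x\phi_s\|$, and also
\[
\|S_x^j\phi_s\|^2=\E\bigl[w_sw_s'\,\mathcal K(v_s,v_s')\,(v_s(x)v_s'(x))^j\bigr]\le L^{-4j}\mathcal Z_s .
\]
Using the first bound for $j\le J$ and the second for $j>J$,
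\[
\sum_\alpha|\alpha|\phi_s(\alpha)^2=\sum_x\sum_{j\ge1}\|S_x^j\phi_s\|^2\le J\sum_x\|S_x\phi_s\|^2+\mathcal Z_s/n .
\]
The definition of $w_s$ gives
\[
\frac1n\Bigl\|\sum_xS_x\phi_s\Bigr\|^2=\E\bigl[w_sw_s'\,\mathcal K(v_s,v_s')\,n\bar v_s\bar v_s'\bigr]\le\ell^2L^{-4}\mathcal Z_s\le\mathcal Z_s/\ell .
\]
Now apply Lemma \ref{LemShift}. By the choice of $\beta$, the terms $\sum_x\|S_x\phi_s\|^2$ cancel, leaving $\partial_s\mathcal Z_s\le2\mathcal Z_s/\ell$. Thus $\mathcal Z_{s_*}\le6e^{2\kappa}$.

The measure $\E[w_{s_*}\nu_{H_{s_*}}]$ has mass $1-o(1)$. By \eqref{EqKernel}, the squared $L^2(\nu_0)$ norm of its density is
\[
\sum_\alpha\ell^{-2|\alpha|}\phi_{s_*}(\alpha)^2\le1+6e^{2\kappa}\ell^{-2}.
\]
So this measure is within $o(1)$ of $\nu_0$ in total variation. After normalization, $\E\mu_{1+H_{s_*}}$ is within $o(1)$ of $\mu$. Since $T+s_*\le t+3\kappa\ell$, the proposition follows.
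\end{proof}

It remains to assemble Theorem \ref{ThmCutoff}. When $\gamma\to0$, it follows from Theorem \ref{ThmLocation}. When $\inf\gamma>0$, fix $\epsilon<1/2$ and let $t$ be the least integer with $d(t)\le1-\epsilon/2$. Section \ref{SecUpper} gives $t\le(6+o(1))\ell/\gamma$, and \eqref{EqTimeLower} gives $t\ge(1-o(1))t_*$. Proposition \ref{PropComplete} shows that $d((1+\delta)t)\to0$ for every fixed $\delta>0$. Since $d(t-1)>1-\epsilon/2$, Lemma \ref{LemDiscrete} shows that $\tau(\epsilon)$ and $\tau(1-\epsilon)$ are both $(1+o(1))\,nt/2$. Every subsequence has a further subsequence in one of these two cases, so Theorem \ref{ThmCutoff} is proved.

\end{document}
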